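\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\title{Frobenius reductions and Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Kb}{\overline{\mathcal{K}}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Db}{\mathbf{D}}
\newcommand{\pH}{{}^{p}\mathcal{H}}
\DeclareMathOperator{\id}{id}
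\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\begin{abstract}
We extend Hrushovski's twisted Lang--Weil estimate from the cardinalities of finite sets to cohomology in every dimension. For a perverse sheaf on $Y\times Y$, where $\dim Y=n$, the cohomology of its restriction to the graph of the $q$-Frobenius has dimension $O(q^{n-|j|})$ at distance $|j|$ from the middle degree. In the middle degree it has dimension $(c+o(1))q^n$, and it is asymptotically pure if the sheaf is pure. As applications, we obtain the asymptotics of Betti numbers of Frobenius reductions of difference schemes, and of difference torsors under arbitrary connected algebraic groups.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

In this paper, we describe the \'etale cohomology of Frobenius reductions of difference schemes, asymptotically in the power of Frobenius. A system of algebraic difference equations can be written in first order form: one is given morphisms of varieties $\alpha,\beta:V\to Y$ and looks for points $v$ with $\beta(v)=\sigma(\alpha(v))$. Replacing $\sigma$ by the Frobenius morphism $F_q$ produces an ordinary variety
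$$M_q:=\{v\in V\ |\ \beta(v)=F_q(\alpha(v))\},$$
the \emph{Frobenius reduction} of the system. If $V$ and $Y$ are irreducible of dimension $n$, and $\alpha,\beta$ are quasi-finite, then for large $q$ the set $M_q$ has $cq^n+O(q^{n-1/2})$ elements, with an explicit $c>0$. This is the twisted Lang--Weil estimate of Hrushovski \cite{Hr} (see \cite{SV} for a geometric proof), the basic link between difference algebraic geometry and geometry in positive characteristic.

When $\dim V=n+d$, the expected dimension of $M_q$ is $d$. Hermitian varieties, Deligne--Lusztig varieties and Lang covers all arise in this way. The dimension of $M_q$ and its points over large finite fields were studied in \cite{HHYZ}. We are not aware of general results on its individual Betti numbers beyond polynomial upper bounds.

Our starting point was the work of Cha{\l}upnik and Kowalski \cite{CK}. They built cohomology theories for sheaves on difference schemes and used them to classify difference torsors, with Frobenius as the guiding example. Once $\sigma$ is specialized to $F_q$, such a torsor becomes a cover of large degree. One would like to know how much cohomology these covers carry, and in which degrees. We answer this to leading order, for difference torsors and for difference equations in general.

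It is best to replace $V$ by an arbitrary perverse sheaf $\K$ on $Y\times Y$. Let $Y$ be smooth and geometrically irreducible of dimension $n$ over a finite field, and set
$$H^j_q(\K):=H^{j-n}_c\big(Y,(\id,F_q)^*\K\big).$$
We prove the following, with no restriction on the characteristic or on wild ramification.
\begin{enumerate}
\item For each $j$, we have $\dim H^j_q(\K)=O(q^{n-|j|})$ (Theorem \ref{vanish}). The exponents are optimal.
\item The sequence $q^{-n}\dim H^0_q(\K)$ converges (Theorem \ref{limit}).
\item If $\K$ is pure of weight $w$, then all but $O(q^{n-1})$ of the Frobenius eigenvalues on $H^0_q(\K)$ have weight $w-n$ (Theorem \ref{pure}).
\end{enumerate}
In particular, for \emph{any} $V$ and any $i$, the $i$-th compactly supported Betti number of $M_q$ divided by $q^n$ has a limit. If $V$ is smooth and finite over $Y\times Y$, then all but $O(q^{n-1})$ dimensions of the cohomology of $M_q$ lie in degree $d$ and have weight $d$, although $M_q$ may be singular and incomplete.

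For difference torsors, we get an analogue of L\"uck's approximation theorem \cite{Lu}. Given any morphism from a variety to a connected algebraic group $G$, the Betti numbers of the associated Lang covers, divided by $|G(\Ff_q)|$, converge (Theorem \ref{torsors}). We also get a vanishing theorem for perverse sheaves on $G$. For commutative $G$, results of this kind are due to Katz--Laumon \cite{KL}, Gabber--Loeser \cite{GL} and, in general, Forey--Fres\'an--Kowalski \cite{FFK}; see also \cite{BS} for uniform results on tori. Our statement does not require commutativity.

The main tool is Sawin's theory of complexity \cite{QST}, in particular the fact that its estimates are \emph{linear}. Statement (1) follows from it one coordinate at a time. Statements (2) and (3) rest on a moving lemma: translating the graph of Frobenius in $\Pp^n\times\Pp^n$ changes the cohomology by only $O(q^{n-1})$. Moving cycles is also a central idea in \cite{Hr}, where it is controlled by valued difference fields. Here we use Lang's isogeny, which repeats each jump of cohomology $q$ times in a family whose total complexity is $O(q^n)$. This gives (2) for the affine space, through a Cauchy sequence argument reminiscent of \cite{Mo}. To reach an arbitrary $Y$, we use a pencil of correspondences given by the Riemann--Roch theorem, in the spirit of Mattuck--Tate \cite{MT} and of the Stepanov--Bombieri method \cite{Bo}. The passage from an upper bound to a lower bound is borrowed from \cite{Bo}. Weights are used only for (3).

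Two points are left open. When $Y$ is rational, the error term in (2) is $O(q^{n-1})$. In general we only prove that it is $o(q^n)$, which for finite correspondences is weaker than Hrushovski's bound. We also do not know whether the limit in (2) is always a rational number.

Section \ref{secconv} fixes the notation. Statement (1) is proved in Section \ref{secvan}, statement (2) in Sections \ref{secaff} and \ref{secgen}, and statement (3) in Section \ref{secwt}. The applications are collected in Section \ref{secapp}.

\section{Notation and conventions}\label{secconv}
We list here the notation and the general results on sheaves that are quoted later.
\begin{itemize}
\item The field $k$ is algebraically closed of characteristic $p>0$, and $q$ is a power of $p$. Varieties are reduced and quasi-projective over $k$. We fix a prime $\ell\neq p$ and put $\Lambda:=\overline{\mathbb{Q}}_\ell$.
\item We write $\Db(X)$ for the bounded derived category of constructible $\Lambda$-sheaves, and $\pH^i$ for perverse cohomology. All functors are derived, and Tate twists are suppressed. We put $b^i_c(X):=\dim H^i_c(X,\Lambda)$. For a complex of vector spaces $R$, we put $\|R\|:=\sum_i\dim H^i(R)$.
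\item If $X$ is defined over a subfield of $\Ff_q$, then $F=F_q:X\to X$ is the $k$-morphism raising coordinates to the $q$-th power. It is a universal homeomorphism with zero differential.
\item The degree of an \'etale morphism with irreducible target is the cardinality of its general fibre.
\item The notation $A\ll B$ means $A=O(B)$.
\end{itemize}
We use the following properties of perverse sheaves \cite[Sections 4.1, 4.2]{BBD}.
\begin{enumerate}
\item[(P1)] If $f$ is affine with fibres of dimension at most $e$, then $f_!$ has perverse amplitude in $[0,e]$.
\item[(P2)] If $f$ is smooth of relative dimension $e$, then $f^*[e]$ preserves perversity. If the fibres are also connected and $\A$ is perverse, then the adjunction map $\A\to f^*(\pH^e(f_!\A))[e]$ is an epimorphism.
\item[(P3)] If $i$ is a closed immersion locally given by $e$ equations, then $i^*$ has perverse amplitude in $[-e,0]$. For a perverse $\A$, the sheaf $i_*\pH^0(i^*\A)$ is the largest quotient of $\A$ supported on the image of $i$.
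\end{enumerate}
Let $X\subseteq\Pp^m$ be locally closed and $\A\in\Db(X)$. Extend $\A$ by zero, restrict it to a generic linear subspace of dimension $e$, and take the sum of the Betti numbers. The maximum of these sums over $0\leqslant e\leqslant m$ is the \emph{complexity} $c(\A)$ of \cite{QST}. Affine spaces carry their standard embeddings, and $\Pp^n\times\Pp^n$ carries the Segre embedding. The following is contained in the definition and in \cite[Theorems 6.8, 6.15, Proposition 6.21]{QST}.
\begin{enumerate}
\item[(C1)] Complexity is invariant under shifts and subadditive in distinguished triangles, and $c(\A^{\oplus r})=rc(\A)$. It bounds $\|R\Gamma_c(X,\A)\|$ and, on an affine space, the generic rank.
\item[(C2)] We have $c(\A\otimes\B)\ll c(\A)c(\B)$, $c(f^*\A)\ll c(\A)$ and $c(f_!\A)\ll c(\A)$.
\item[(C3)] The sum of the complexities of the Jordan--H\"older factors of all the $\pH^i(\A)$ is $\ll c(\A)$. Hence every subquotient of $\pH^i(\A)$ has complexity $\ll c(\A)$.
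\end{enumerate}
The implied constants depend only on the embedding dimensions and on the number and degrees of the polynomials defining the varieties and $f$. The same data bound the complexity of the constant sheaf.

Our results on affine and projective spaces hold for all $k$ and $q$, with uniform constants. For other varieties we work in the following setting.
\begin{assumption}\label{mainass}
Whenever the letter $Y$ is used, $k=\overline{\Ff}_p$ and $Y$ is a smooth, geometrically irreducible variety of dimension $n\geqslant 1$, defined over a finite field $\Ff_{q_0}$. The number $q$ then runs through the powers of $q_0$, and implied constants may depend on everything except $q$.
\end{assumption}

\section{Vanishing}\label{secvan}
This section introduces the cohomology groups to be studied and bounds them from above.

\subsection{Definitions and examples}
\begin{definition}
Let $X$ be a variety defined over a subfield of $\Ff_q$.
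\begin{enumerate}
\item A \emph{kernel} on $X$ is an object $\K\in\Db(X\times X)$. We put
$$R_q(\K):=R\Gamma_c\big(X,(\id,F_q)^*\K\big).$$
\item If $X$ has pure dimension $n$, we put
$$H^j_q(\K):=H^{j-n}(R_q(\K)),\quad h^j_q(\K):=\dim H^j_q(\K),\quad \chi_q(\K):=\sum_j(-1)^jh^j_q(\K).$$
\end{enumerate}
\end{definition}
\begin{example}\label{basic}
For $\alpha,\beta:V\to Y$ and $\K=(\alpha,\beta)_!\Lambda[n+d]$, base change gives
$$H^j_q(\K)=H^{d+j}_c(M_q,\Lambda).$$
By (P1), this kernel is perverse if $V$ is smooth of pure dimension $n+d$ and $(\alpha,\beta)$ is quasi-finite and affine. Here are two special cases.
\begin{enumerate}
\item Let $V\subset\Pp^n\times\Pp^n$ be given by $\sum y_iy_i'=0$. Then $M_q$ is the Fermat hypersurface of degree $q+1$. We have $h^0_q\sim q^n$, and the other $h^j_q$ are bounded.
\item Let $Y=\Aa^{n-j}\times\Pp^j$, and let $V$ be the product of the diagonal of $\Aa^{n-j}$ with $\Pp^j\times\Pp^j$. Then $M_q=\Ff_q^{n-j}\times\Pp^j$ and $h^{\pm j}_q=q^{n-j}$.
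\end{enumerate}
\end{example}

\subsection{The affine space}
We begin with a single coordinate, in the presence of parameters. Let $S=\Aa^r$, let $\pr:\Aa^1\times S\to S$ be the projection, and define
$$\iota:\Aa^1\times S\to\Aa^2\times S,\quad \iota(y,s)=(y,y^q,s),\qquad T:=\pr_!\iota^*.$$
\begin{lemma}\label{onevar}
If $\K$ is perverse on $\Aa^2\times S$, then $\pH^i(T\K)=0$ for $|i|>1$, and
$$c(\pH^i(T\K))\ll q^{-i}c(\K).$$
The constant depends only on $r$.
\end{lemma}
\begin{proof}
By (P3), the complex $\iota^*\K$ has only two perverse cohomology sheaves, $\A$ in degree $-1$ and $\B$ in degree $0$, and $\iota_*\B$ is a quotient of $\K$. By (P1), we get the first claim, the equality $\pH^1(T\K)=\pH^1(\pr_!\B)$, and an exact sequence
\begin{equation}\label{ses}
0\to\pH^1(\pr_!\A)\to\pH^0(T\K)\to\pH^0(\pr_!\B)\to0.
\end{equation}

\emph{Degree $-1$.} The image $\Gamma$ of $\iota$ is a hypersurface of degree $q$ and a subgroup of the vector group $\Aa^2\times S$. Its intersection with an affine subspace is empty or a coset of a closed subgroup. By B\'ezout's theorem this coset has at most $q$ components, and their reduced structures are affine spaces. Hence $c(\Lambda_\Gamma)\leqslant q$. Since $T\K$ is the direct image of $\K\otimes\Lambda_\Gamma$, the bound follows from (C2) and (C3).

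\emph{Degree $1$.} Let $\Q:=\pH^1(\pr_!\B)$. By (P2), the sheaf $\iota_*\pr^*\Q[1]$ is a quotient of $\iota_*\B$, hence of $\K$. Thus its complexity is $\ll c(\K)$. Restrict it to $\{y=y'\}\times S$ and take the direct image on $S$. The result is a sum of $q$ copies of $\Q[1]$. Therefore $qc(\Q)\ll c(\K)$.

\emph{Degree $0$.} The last term of \eqref{ses} has complexity $\ll c(\K)$, because $\pr_!\B$ is the direct image of the quotient $\iota_*\B$ of $\K$. Let $\Q'$ be the first term. By (P2), there is an exact sequence
$$0\to\A'\to\A\to\pr^*\Q'[1]\to0.$$
Choose $a\in k$ such that no simple factor of $\A$ or $\B$ is supported on $\{a\}\times S$, and let $i_a$ be the inclusion of this divisor. By (P3), the functor $i_a^*[-1]$ sends $\A'$, $\A$ and $\B$ to perverse sheaves. Hence $\Q'$ is a quotient of
$$i_a^*\A[-1]=\pH^{-2}\big(\K|_{\{(a,a^q)\}\times S}\big).$$
By (C2) and (C3), we obtain $c(\Q')\ll c(\K)$.
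\end{proof}
Let $T_m:\Db(\Aa^m\times\Aa^m\times S)\to\Db(S)$ be the functor which restricts a complex to the product of the graph of $F_q$ with $S$, and then takes the direct image with compact support.
\begin{prop}\label{manyvar}
For any complex $\K$, with constants depending only on $m$ and $r$, we have:
\begin{enumerate}
\item $\sum_iq^ic(\pH^i(T_m\K))\ll\sum_iq^ic(\pH^i(\K))$;
\item $c(T_m\K)\ll q^mc(\K)$.
\end{enumerate}
\end{prop}
\begin{proof}
The functor $T_m$ is a composition of $m$ functors of the form $T$, so we may assume that $m=1$. The sheaf $\pH^i(T\K)$ has a filtration whose graded pieces are subquotients of $\pH^e(T(\pH^{i-e}\K))$, for $e=-1,0,1$. By Lemma \ref{onevar} and (C3), these pieces have complexity $\ll q^{-e}c(\pH^{i-e}\K)$. Both items follow by summation.
\end{proof}
Taking $S$ to be a point, we get
\begin{equation}\label{upper}
\dim H^i(R_q(\K))\ll q^{-i}c(\K)\qquad\text{for }\K\in{}^p\Db^{\leqslant0}(\Aa^m\times\Aa^m).
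\end{equation}
This already has a concrete consequence, which involves no sheaves.
\begin{cor}\label{poly}
Let $V\subseteq\Aa^m\times\Aa^m$ be the zero set of $r$ polynomials of degree at most $\delta$, and let $N=\dim V$. Then, for all $i$, $k$ and $q$,
$$b^i_c\big(\{y\in\Aa^m\ |\ (y,F_q(y))\in V\}\big)\leqslant C(m,r,\delta)\,q^{N-i}.$$
\end{cor}
\begin{proof}
Apply \eqref{upper} to $\Lambda_V[N]$.
\end{proof}

\subsection{Arbitrary varieties}
Let $X$ be smooth and affine of pure dimension $e$. The graph of $F$ is locally given by $e$ equations in $X\times X$. Hence (P3) and (P1) give
\begin{equation}\label{artin}
H^i(R_q(\K))=0\qquad\text{for $i<-e$ and $\K$ perverse}.
\end{equation}
\begin{lemma}\label{boundary}
Let $k=\overline{\Ff}_p$.
\begin{enumerate}
\item If $X$ is defined over $\Ff_{q_0}$ and $\dim X\leqslant e$, then $\|R_q(\K)\|=O(q^e)$ for each kernel $\K$ on $X$.
\item If a kernel $\K$ on $Y$ vanishes on $U\times U$ for a non-empty open $U\subseteq Y$, then $\|R_q(\K)\|=O(q^{n-1})$.
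\end{enumerate}
\end{lemma}
\begin{proof}
For item (1), we stratify $X$ over $\Ff_{q_0}$ and reduce to the case where $X$ is smooth, affine and of pure dimension $e$, and $\K$ is perverse. After a closed embedding into an affine space, the claim follows from \eqref{upper} and \eqref{artin}.

For item (2), we shrink $U$ so that it is defined over $\Ff_{q_0}$ and apply item (1) to $Y\setminus U$.
\end{proof}
In particular, replacing $Y$ by a non-empty open subset defined over $\Ff_{q_0}$ changes each $h^j_q(\K)$ by $O(q^{n-1})$.
\begin{theorem}\label{vanish}
If $\K$ is a perverse kernel on $Y$, then for every $j$ we have
$$h^j_q(\K)=O(q^{n-|j|}).$$
\end{theorem}
\begin{proof}
Stratify $Y$ over $\Ff_{q_0}$ by smooth affine equidimensional varieties. Let $X$ be a stratum of codimension $e$, and let $\K_X$ be the restriction of $\K$ to $X\times X$. It suffices to bound $H^{j-n}(R_q(\K_X))$. By (P3), the complex $\K_X$ lies in perverse degrees $[-2e,0]$.

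For $j\geqslant0$, the bound is \eqref{upper}. For $j<0$, the group vanishes by \eqref{artin} unless $j-n\geqslant-2e-(n-e)$, that is, unless $e\geqslant|j|$. In that case, Lemma \ref{boundary}(1) gives the bound $O(q^{n-e})$.
\end{proof}
Example \ref{basic}(2) shows that the exponents cannot be lowered.

\section{Degree of a kernel on the affine space}\label{secaff}
We now turn to the middle degree for $\Aa^n$. Unless stated otherwise, the implied constants in this section depend only on $n$.

\subsection{Moving the graph of Frobenius}
For $\N\in\Db(\Aa^1)$ and $t\in k$, let $\Psi_t(\N)$ be the complex of nearby cycles at $t$. It is isomorphic to the geometric generic stalk of $\N$. Let $\Phi_t(\N)$ be the cone of the specialization map $\N_t\to\Psi_t(\N)$, and put $v_t(\N):=\|\Phi_t(\N)\|$.
\begin{lemma}\label{drops}
We have $\sum_{t\in k}v_t(\N)\ll c(\N)$.
\end{lemma}
\begin{proof}
The function $v_t$ is subadditive in triangles. By (C3), we may therefore assume that $\N$ is a simple perverse sheaf. The punctual case is clear. Otherwise $\N=\mathcal{F}[1]$ for a middle extension sheaf $\mathcal{F}$, and $v_t(\N)$ is the drop of rank of $\mathcal{F}$ at $t$. The Grothendieck--Ogg--Shafarevich formula gives
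$$\sum_tv_t(\N)\leqslant\operatorname{rank}(\mathcal{F})-\chi_c(\Aa^1,\mathcal{F})\leqslant2c(\N).\qedhere$$
\end{proof}
For a kernel $\K$ on $\Pp^n$ and $g\in\SL_{n+1}(k)$, we put
$$R_q(\K,g):=R\Gamma\big(\Pp^n,(\id,gF)^*\K\big).$$
Let $u(t)=1+tE_{ab}$, with $a\neq b$, be a one-parameter group of elementary matrices. Pull $\K$ back along $(y,t)\mapsto(y,gu(t)F(y))$, and let $\N\in\Db(\Aa^1)$ be the direct image. Its stalks are $\N_t=R_q(\K,gu(t))$.
\begin{prop}\label{moving}
For all $g$ and $q$, we have:
\begin{enumerate}
\item $\sum_tv_t(\N)\ll q^{n-1}c(\K)$;
\item $\sum_i\big|\dim H^i(R_q(\K,g))-\dim H^i(R_q(\K))\big|\ll q^{n-1}c(\K)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\widetilde{\K}$ be the pullback of $\K$ along
$$\Pp^n\times\Pp^n\times\Aa^1\to\Pp^n\times\Pp^n,\qquad(y,y',s)\mapsto(u(s)y,\,gu(s)y').$$
The degree of this map does not depend on $q$. Restrict $\widetilde{\K}$ to $y'=F(y)$, and let $\widetilde{\N}$ be the direct image on the $s$-line. The standard affine cells of $\Pp^n$ are stable under $F$. Applying (C2) and Proposition \ref{manyvar}(2) to each cell, we get
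$$c(\widetilde{\N})\ll q^nc(\K).$$

On the other hand, the substitution $z=u(s)y$ gives
$$\big(u(s)y,\,gu(s)F(y)\big)=\big(z,\,gu(s-s^q)F(z)\big).$$
Hence $\widetilde{\N}\cong\lambda^*\N$, where $\lambda(s)=s-s^q$ is the Lang isogeny of $\Aa^1$. It is \'etale, and each of its fibres has $q$ points. By Lemma \ref{drops},
$$q\sum_tv_t(\N)=\sum_sv_s(\widetilde{\N})\ll q^nc(\K).$$
This proves item (1).

The Betti numbers of $\N_t$ differ from the generic ones by at most $v_t(\N)$ in total. So multiplying $g$ on the right by an elementary matrix changes them by $\ll q^{n-1}c(\K)$. Every element of $\SL_{n+1}(k)$ is a product of a number of elementary matrices that is bounded in terms of $n$. Item (2) follows.
\end{proof}

\subsection{Convergence}
The \emph{convolution} of two kernels on $\Aa^n$ is
$$\K*\Ll:=(\pr_{13})_!(\pr_{12}^*\K\otimes\pr_{23}^*\Ll)[-n].$$
Its unit is $\Lambda_\Delta[n]$, where $\Delta$ is the diagonal.
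\begin{lemma}\label{swap}
We have
$$\chi_{q^2}(\K*\Ll)=\chi_q(\K)\chi_q(\Ll)+O\big(q^{2n-1}c(\K)c(\Ll)\big).$$
\end{lemma}
\begin{proof}
Let $\Ll':=(F\times F)^*\Ll$. The map $F\times F$ is a universal homeomorphism which takes generic linear subspaces to generic linear subspaces. Hence $c(\Ll')=c(\Ll)$ and $\chi_q(\Ll')=\chi_q(\Ll)$.

Consider the kernel $\mathcal{M}$ on $\Aa^{2n}$ given, in the evident notation for pullbacks, by
$$\mathcal{M}\big((y,z),(y',z')\big)=\K(y,y')\otimes\Ll'(z,z').$$
We extend it by zero to a kernel on $\Pp^{2n}$. Then $c(\mathcal{M})\ll c(\K)c(\Ll)$, and by the K\"unneth formula $R_q(\mathcal{M})$ has Euler characteristic $\chi_q(\K)\chi_q(\Ll)$.

Let $g\in\SL_{2n+1}(k)$ induce the exchange of $y'$ and $z'$. Then
$$R_q(\mathcal{M},g)=R\Gamma_c\big(\Aa^{2n},\K(y,F(z))\otimes\Ll(F(z),F^2(y))\big).$$
The substitution $w=F(z)$ is a universal homeomorphism, so this complex is $R_{q^2}(\K*\Ll)[n]$. Its Euler characteristic is $\chi_{q^2}(\K*\Ll)$. We conclude by Proposition \ref{moving}(2).
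\end{proof}
\begin{theorem}\label{affine}
For every kernel $\K$ on $\Aa^n$, the limit
$$\deg\K:=\lim_{q\to\infty}q^{-n}\chi_q(\K)$$
exists. It is additive in distinguished triangles and has the following properties.
\begin{enumerate}
\item For all $q$, we have $|\chi_q(\K)-q^n\deg\K|\ll q^{n-1}c(\K)$.
\item We have $\deg(\K*\Ll)=\deg\K\cdot\deg\Ll$.
\item If $\K$ is perverse, then $|h^0_q(\K)-q^n\deg\K|\ll q^{n-1}c(\K)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $r_q:=q^{-n}\chi_q(\K)$. Lemma \ref{swap} with $\Ll=\Lambda_\Delta[n]$ gives
\begin{equation}\label{square}
r_{q^2}=r_q+O(c(\K)/q).
\end{equation}
Next, let $\Ll$ be the constant sheaf on $\{(w,x)\ |\ w=F_{p^2}(x)\}$, shifted by $n$. Then
$$\chi_q(\Ll)=(p^2q)^n,\qquad\chi_{q^2}(\K*\Ll)=\chi_{p^2q^2}(\K).$$
Lemma \ref{swap} now gives $r_{p^2q^2}=r_q+O_p(c(\K)/q)$, where the constant may depend on $p$. Comparing this with \eqref{square} for $pq$, we obtain
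$$r_{pq}-r_q=O_p(c(\K)/q).$$
Thus $(r_q)$ is a Cauchy sequence, and the limit exists. Additivity is clear.

Summing \eqref{square} over $q,q^2,q^4,\ldots$ proves item (1), with a constant independent of $p$. Item (2) follows from Lemma \ref{swap}. Item (3) follows from item (1), \eqref{upper} and \eqref{artin}.
\end{proof}

\subsection{Correspondences}
We will need one computation of degrees.
\begin{definition}
A \emph{correspondence} on a smooth variety $X$ is an affine variety $W$ together with \'etale morphisms $\alpha,\beta:W\to X$. It acts on kernels by
$$W\circ\K:=(\alpha\times\id)_!(\beta\times\id)^*\K.$$
\end{definition}
This operation preserves perversity by (P1) and (P2). Base change gives
\begin{equation}\label{corr}
R_q(W\circ\K)=R\Gamma_c\big(W,(\beta,F\alpha)^*\K\big).
\end{equation}
For $X=\Aa^n$, we have $W\circ\K=[W]*\K$, where $[W]:=(\alpha,\beta)_!\Lambda[n]$.
\begin{lemma}\label{degcorr}
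If $W$ is a correspondence on $\Aa^n$, then $\deg[W]=\deg\alpha$. Consequently, $\deg(W\circ\K)=\deg\alpha\cdot\deg\K$.
\end{lemma}
\begin{proof}
Let $\overline{W}$ be a compactification of $W$ over $\Pp^n\times\Pp^n$. Its boundary has dimension less than $n$. Since $\SL_{n+1}$ acts transitively on $\Pp^n$, the graph of $gF$ misses the image of this boundary for general $g$. The scheme $\{\beta=gF\alpha\}\subset W$ is finite and reduced, because $\beta$ is \'etale and $dF=0$. Its cardinality is therefore the intersection number of $\overline{W}$ with the graph.

Let $h_1,h_2$ be the two hyperplane classes. The graph has class $\sum_iq^ih_1^ih_2^{n-i}$, and $\overline{W}\cdot h_1^n=\deg\alpha$. So the intersection number is $q^n\deg\alpha+O_W(q^{n-1})$. Proposition \ref{moving}(2) gives the first claim, and Theorem \ref{affine}(2) gives the second.
\end{proof}

\section{Degree of a kernel on an arbitrary variety}\label{secgen}
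Here we transfer Theorem \ref{affine} to $Y$. Choose a non-empty affine open $U\subseteq Y$ and an \'etale morphism $\pi:U\to\Aa^n$, both defined over $\Ff_{q_0}$. Let $D:=\deg\pi$. We fix a perverse kernel $\K$ on $U$ and put
$$\Kb:=(\pi\times\pi)_!\K.$$
This is a perverse kernel on $\Aa^n$. We will show that $q^{-n}h^0_q(\K)$ tends to $\deg\Kb/D$.

\subsection{Pencils of correspondences}
For a correspondence $W$ on $U$, we abbreviate $h^0_q(W\circ\K)$ to $h_q(W)$. This number is additive in disjoint unions. By Lemma \ref{boundary}(2), passing to a dense affine open subset of $W$ changes it by $O(q^{n-1})$.

A correspondence $W$ on $\Aa^n$ has an inverse image
$$\pi^{-1}W:=\{(x,w,x')\in U\times W\times U\ |\ \pi(x)=\alpha(w),\ \pi(x')=\beta(w)\}.$$
It is a correspondence on $U$, by means of $x$ and $x'$.
\begin{lemma}\label{pullback}
We have $R_q(\pi^{-1}W\circ\K)\cong R_q(W\circ\Kb)$, and
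$$h_q(\pi^{-1}W)=q^n\deg\alpha\cdot\deg\Kb+O\big(q^{n-1}c([W])\big).$$
\end{lemma}
\begin{proof}
Since $\pi$ is \'etale, the square formed by $\pi$ and the two Frobenius morphisms is Cartesian. Hence $\pi^{-1}W$, with its map $(x',F(x))$ to $U\times U$, is the pullback of $\pi\times\pi$ along $(\beta,F\alpha):W\to\Aa^n\times\Aa^n$. The isomorphism follows from \eqref{corr} and base change. The estimate then follows from Theorem \ref{affine}(3), Lemma \ref{degcorr} and (C2).
\end{proof}
\begin{definition}
A \emph{pencil} is an affine variety $Z$ with morphisms $\alpha,\beta:Z\to U$ and $t:Z\to\Aa^1$ such that $(\alpha,t)$ and $(\beta,t)$ are \'etale.
\end{definition}
The fibres $Z_t$ of a pencil are correspondences on $U$. For a fixed $q$, the number $h_q(Z_t)$ is the same for all but finitely many $t$. We denote this value by $h_q(Z_\eta)$.
\begin{lemma}\label{pencil}
Let $Z$ be a pencil.
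\begin{enumerate}
\item We have $h_q(Z_0)\leqslant h_q(Z_\eta)$.
\item If $\deg(\alpha|_{Z_0})=\deg(\alpha,t)$, then $h_q(Z_\eta)\leqslant h_q(Z_0)+O(q^{n-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\N:=t_!(\beta,F\alpha)^*\K$. Its stalks are the complexes $R_q(Z_t\circ\K)$. The complex
$$\big((\alpha,t)\times\id\big)_!(\beta\times\id)^*\K[1]$$
is perverse on $U\times\Aa^1\times U$. We obtain $\N[1]$ from it by restricting to a smooth subvariety of codimension $n$ and taking the direct image along an affine map. By (P3) and (P1), we have $\N[1-n]\in{}^p\Db^{\geqslant0}(\Aa^1)$. Therefore the ordinary cohomology sheaf $\mathcal{H}^{-n}(\N)$ has no non-zero sections with finite support. Its stalk at $0$ thus embeds into its generic stalk, which is item (1).

For item (2), let $Z^\pi_t$ denote $Z_t$ viewed as a correspondence on $\Aa^n$ by means of $\pi\alpha$ and $\pi\beta$. The correspondences $\pi^{-1}Z^\pi_t$ are the fibres of a pencil $\widetilde{Z}$. As $\pi$ is \'etale and separated, $Z$ is open and closed in $\widetilde{Z}$. Item (1), applied to the complement of $Z$, gives
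$$h_q(Z_\eta)-h_q(Z_0)\leqslant h_q(\widetilde{Z}_\eta)-h_q(\widetilde{Z}_0).$$
The kernels $[Z^\pi_t]$ are the fibres of a single complex on $\Aa^{2n}\times\Aa^1$. By (C2), their complexity is bounded independently of $t$. By Lemma \ref{pullback} and our hypothesis, both terms on the right are equal to
$$q^nD\deg(\alpha,t)\deg\Kb+O(q^{n-1}).\qedhere$$
\end{proof}

\subsection{The upper bound}
We now construct a pencil which joins a large multiple of the diagonal to a correspondence coming from $\Aa^n$.
\begin{prop}\label{limsup}
We have $\limsup q^{-n}h^0_q(\K)\leqslant\deg\Kb/D$.
\end{prop}
\begin{proof}
\emph{Step 1: a family of curves.} By Bertini's theorem \cite[Th\'eor\`eme 6.10]{Jo}, the lines in $\Aa^n$ whose preimage in $U$ is geometrically irreducible contain a dense open subset of the variety of lines. (For $n=1$ this is trivial.) Choose a point $o\in\Aa^n(k)$ on a line belonging to this open subset. Put $\theta_a(z):=o+a(z-o)$ and
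$$X:=\{(y,y',a)\in U\times U\times\mathbb{G}_m\ |\ \pi(y')=\theta_a(\pi(y))\},\qquad\alpha:=y,\quad\beta:=y'.$$
The maps $(\alpha,a)$ and $(\beta,a)$ are \'etale, so $X$ is smooth and affine. The generic fibre of $\alpha$ is open in the preimage of the generic line through $o$. It is therefore a geometrically integral curve over $k(U)$, and $X$ is irreducible. Let $\gamma$ be the genus of the function field $k(X)/k(U)$.

The diagonal $\Delta=\{(y,y,1)\}$ is a component of the smooth divisor $\{a=1\}$. It defines a place of degree one of $k(X)/k(U)$.

\emph{Step 2: a function.} Let $m$ be a power of $\ell$, and let $r$ be the least integer with $rD\geqslant m+2\gamma$. Choose distinct $a_1,\ldots,a_r\in k\setminus\{0,1\}$, and let $W\subset X$ be the union of the divisors $\{a=a_i\}$. Then $W$ is the inverse image under $\pi$ of the disjoint union of the graphs of the $\theta_{a_i}$. By Lemma \ref{pullback},
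\begin{equation}\label{atinf}
h_q(W)=rq^n\deg\Kb+O(q^{n-1}).
\end{equation}

As a divisor of $k(X)/k(U)$, the variety $W$ is reduced of degree $rD$. The divisor $W-m\Delta$ has degree at least $2\gamma$, so by the Riemann--Roch theorem its linear system has no base points. Since $k(U)$ is infinite, there is $f\in k(X)$ whose polar divisor over $k(U)$ is exactly $W$ and which has order exactly $m$ along $\Delta$. In particular,
$$[k(X):k(U)(f)]=rD.$$

The poles along $W$ are simple, so $(\alpha,1/f)$ and $(\beta,1/f)$ are \'etale at the generic points of $W$. Remove from $X$ finitely many prime divisors, different from $\Delta$ and from the components of $W$. In this way we obtain an affine open $X_1\subseteq X$ on which:
\begin{itemize}
\item $f$ has no zeros or poles other than $\Delta$ and $W$;
\item $\tau:=a-1$ vanishes only on $\Delta$;
\item $(\alpha,1/f)$ and $(\beta,1/f)$ are \'etale away from $\Delta$.
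\end{itemize}

\emph{Step 3: the first pencil.} The variety $Z:=X_1\setminus\Delta$, with $t:=1/f$, is a pencil. Its fibre $Z_0$ is dense and open in $W$, and
$$\deg(\alpha|_{Z_0})=rD=\deg(\alpha,t).$$
By Lemma \ref{pencil}(2) and \eqref{atinf},
\begin{equation}\label{generic}
h_q(Z_\eta)\leqslant rq^n\deg\Kb+O(q^{n-1}).
\end{equation}

\emph{Step 4: the second pencil.} The function $f/\tau^m$ is a unit on $X_1\setminus W$. Let $Z'$ be the \'etale cover of $X_1\setminus W$ given by $v^m=f/\tau^m$, and put $s:=\tau v$. Away from $s=0$, the variety $Z'$ is the base change of $Z$ along $t=s^{-m}$. Along $s=0$ we have $ds=v\,da$. Hence $(\alpha,s)$ and $(\beta,s)$ are \'etale everywhere, and $Z'$ is a pencil with $h_q(Z'_\eta)=h_q(Z_\eta)$. By Lemma \ref{pencil}(1),
\begin{equation}\label{special}
h_q(Z'_0)\leqslant h_q(Z_\eta).
\end{equation}

On $Z'_0$ we have $\alpha=\beta$, and this map is a $\mu_m$-torsor over a dense open $U'\subseteq U$. By \eqref{corr},
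$$R_q(Z'_0\circ\K)=\bigoplus_\psi R\Gamma_c\big(U',(\id,F)^*\K\otimes\Ll_\psi\big),$$
where the $\Ll_\psi$ are the rank one local systems given by the $m$ characters of $\mu_m$. Since $m$ is a power of $\ell$, each $\Ll_\psi$ has trivial reduction modulo the maximal ideal of the ring of coefficients. The Euler characteristic of an $\ell$-adic complex equals that of the reduction of an integral model. So all the summands have the same Euler characteristic. Theorem \ref{vanish} and Lemma \ref{boundary}(2) now give
\begin{equation}\label{atzero}
h_q(Z'_0)=m\,h^0_q(\K)+O(q^{n-1}).
\end{equation}

\emph{Step 5: conclusion.} For a fixed $m$, the relations \eqref{generic}, \eqref{special} and \eqref{atzero} yield
$$\limsup q^{-n}h^0_q(\K)\leqslant\frac{r}{m}\deg\Kb.$$
The genus $\gamma$ does not depend on $m$, so $r/m\to1/D$ as $m\to\infty$.
\end{proof}

\subsection{The limit}
\begin{theorem}\label{limit}
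Let $\K$ be a perverse kernel on $Y$.
\begin{enumerate}
\item The limit $\deg\K:=\lim q^{-n}h^0_q(\K)$ exists. For any $\pi:U\to\Aa^n$ as above,
$$\deg\K=\frac{\deg\big((\pi\times\pi)_!(\K|_{U\times U})\big)}{\deg\pi}.$$
\item If $Y$ is rational over $k$, then $h^0_q(\K)=q^n\deg\K+O(q^{n-1})$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma \ref{boundary}, we may replace $Y$ by $U$. Let $E:=U\times_{\Aa^n}U$ be the inverse image of the diagonal of $\Aa^n$. It is the disjoint union of the diagonal of $U$ and a correspondence $E'$. Put $\K':=E'\circ\K$. By Lemma \ref{pullback},
$$h^0_q(\K)+h^0_q(\K')=q^n\deg\Kb+O(q^{n-1}).$$
By base change, $(\pi\times\pi)_!(E\circ\K)=U\circ\Kb$, where $U$ is viewed as a correspondence on $\Aa^n$ by means of $(\pi,\pi)$. This kernel has degree $D\deg\Kb$ by Lemma \ref{degcorr}. Therefore
$$\deg\overline{\K'}=(D-1)\deg\Kb.$$
Proposition \ref{limsup}, applied to $\K'$, gives
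$$\liminf q^{-n}h^0_q(\K)\geqslant\deg\Kb-\frac{D-1}{D}\deg\Kb=\frac{\deg\Kb}{D}.$$
Together with Proposition \ref{limsup} for $\K$, this proves item (1).

For item (2), shrink $U$ so that there is an open immersion $\varphi:U\to\Aa^n$ over $k$. For each $q$, we have $F_q\varphi=\varphi'F_q$, where $\varphi'$ is one of the finitely many Galois conjugates of $\varphi$. Then
$$R_q(\K)=R_q\big((\varphi\times\varphi')_!\K\big).$$
Theorem \ref{affine}(3) gives the required error term along the set of $q$ corresponding to each $\varphi'$. By item (1), the leading coefficients agree.
\end{proof}
\begin{cor}\label{complexes}
For any kernel $\K$ on $Y$ and any $j$, we have
$$\lim q^{-n}h^j_q(\K)=\deg\pH^j(\K).$$
If $Y$ is rational over $k$, the error in this limit is $O(1/q)$.
\end{cor}
\begin{proof}
In the spectral sequence $H^a_q(\pH^b(\K))\Rightarrow H^{a+b}_q(\K)$, the terms with $a\neq0$ have dimension $O(q^{n-1})$ by Theorem \ref{vanish}.
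\end{proof}

\section{Weights}\label{secwt}
The moving lemma also controls weights, as we show next. In this section $k=\overline{\Ff}_p$, and sheaves are assumed to come from finite fields. Weights do not change when such a field is enlarged.

Fix an integer $w$. Let $R$ be a complex of vector spaces with an action of Frobenius. We denote by $\varepsilon(R)$ the number of eigenvalues on the spaces $H^i(R)$ whose weight is not $w+i$, counted with multiplicity and summed over $i$. If $R\to R'$ has cone $R''$, then
\begin{equation}\label{cone}
|\varepsilon(R)-\varepsilon(R')|\leqslant\|R''\|.
\end{equation}
\begin{lemma}\label{wtline}
Let $\N\in\Db(\Aa^1)$ be mixed. Then $\varepsilon(\N_t)$ takes the same value $\varepsilon_\eta$ for almost all $t$, and for every $t$ we have
$$|\varepsilon(\N_t)-\varepsilon_\eta|\leqslant3v_t(\N).$$
\end{lemma}
\begin{proof}
On a dense open subset of $\Aa^1$, each $\mathcal{H}^i(\N)$ has a finite filtration whose graded pieces are lisse and pure. This defines $\varepsilon_\eta$.

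Choose a lift of Frobenius in the decomposition group at $t$. By \eqref{cone},
$$|\varepsilon(\N_t)-\varepsilon(\Psi_t(\N))|\leqslant v_t(\N).$$
Let $\nu$ be the logarithm of the local monodromy at $t$. Consider the nearby cycles of a graded piece of weight $w'$. By \cite[1.8.4]{De}, the $e$-th graded part of their monodromy filtration has weight $w'+e$. Hence the number of eigenvalues of weight different from $w'$ is at most twice the rank of $\nu$ on this piece.

The sum of these ranks is at most the rank of $\nu$ on the cohomology of $\Psi_t(\N)$. The latter is at most $v_t(\N)$, because $\nu$ kills the image of the cohomology of $\N_t$. Thus $|\varepsilon(\Psi_t(\N))-\varepsilon_\eta|\leqslant2v_t(\N)$.
\end{proof}
\begin{theorem}\label{pure}
Let $\K$ be a perverse kernel on $Y$ which is pure of weight $w$. Then all but $O(q^{n-1})$ of the Frobenius eigenvalues on $H^0_q(\K)$ have weight $w-n$.
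\end{theorem}
\begin{proof}
We show that $\varepsilon(R_q(\K))=O(q^{n-1})$. Suppose first that $Y=\Pp^n$. The morphism
$$\SL_{n+1}\times\Pp^n\to\Pp^n\times\Pp^n,\qquad(g,y)\mapsto(y,gF(y))$$
is smooth, being a base change of the smooth morphism $(g,z)\mapsto(z,gz)$. So the pullback of $\K$ is pure of weight $w$. Its direct image on $\SL_{n+1}$ is pure as well, by \cite[6.2.6]{De}. On a dense open set where its cohomology sheaves are lisse, the $i$-th one is pointwise pure of weight $w+i$ \cite[6.2.5]{De}. Hence $\varepsilon(R_q(\K,g))=0$ for general $g$.

The complexes $\N$ of Proposition \ref{moving} are mixed \cite[3.3.1]{De}. By Lemma \ref{wtline} and Proposition \ref{moving}(1), multiplying $g$ by an elementary matrix changes $\varepsilon(R_q(\K,g))$ by $O(q^{n-1})$. A bounded number of such steps leads to $g=1$.

For a general $Y$, choose $\pi:U\to\Aa^n$ as in Section \ref{secgen}, and shrink $U$ so that $\pi$ is finite over its image $U_0$. The perverse sheaf $(\pi\times\pi)_*(\K|_{U\times U})$ on $U_0\times U_0$ is pure of weight $w$. So is its intermediate extension $\K'$ to $\Pp^n\times\Pp^n$, by \cite[5.3.2]{BBD}. The first case, Lemma \ref{boundary} and \eqref{cone} give
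$$\varepsilon\big(R_q(\K'|_{U_0\times U_0})\big)=O(q^{n-1}).$$
By Lemma \ref{pullback}, this complex is $R_q(E\circ\K|_{U\times U})$, where $E=U\times_{\Aa^n}U$. It therefore contains $R_q(\K|_{U\times U})$ as a Frobenius-stable direct summand. One more application of Lemma \ref{boundary} and \eqref{cone} takes us back to $Y$.
\end{proof}

\section{Difference equations and difference torsors}\label{secapp}
Finally, we restate the results in geometric terms.

\subsection{Frobenius reductions}
Let $\alpha,\beta:V\to Y$ be morphisms of varieties over $k$, and let $M_q=\{\beta=F_q\alpha\}\subseteq V$.
\begin{theorem}\label{reductions}
The Frobenius reductions $M_q$ have the following properties.
\begin{enumerate}
\item For every $i$, the sequence $q^{-n}b^i_c(M_q)$ converges. If $Y$ is rational over $k$, the error is $O(1/q)$.
\item If $V$ is smooth of pure dimension $n+d$ and $(\alpha,\beta)$ is quasi-finite and affine, then $b^{d+j}_c(M_q)=O(q^{n-|j|})$ for every $j$.
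\item If moreover $(\alpha,\beta)$ is finite, then all but $O(q^{n-1})$ of the Frobenius eigenvalues on $H^d_c(M_q,\Lambda)$ have weight $d$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Corollary \ref{complexes} and Theorems \ref{vanish} and \ref{pure} to the kernel of Example \ref{basic}. In item (3), this kernel is pure of weight $n+d$.
\end{proof}
\begin{example}
Suppose that $V$ is affine and that $\alpha,\beta$ are \'etale. After restricting to $U\times U$, we may apply Theorem \ref{limit}(1) and Lemma \ref{degcorr}. They give
$$|M_q|=(\deg\alpha+o(1))\,q^n.$$
This is the main term of Hrushovski's estimate in the separable case. That estimate was not used in our proofs.
\end{example}

\subsection{Difference torsors}
Let $G$ be a smooth connected algebraic group of dimension $n\geqslant1$ over $\Ff_{q_0}$. Let $\sigma_G$ be an endomorphism of $G$ over $k$, so that $(G,\sigma_G)$ is a difference group scheme over $(k,x\mapsto x^q)$ in the sense of \cite{CK}. For $a\in G(k)$, the equation
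$$\sigma(g)=\sigma_G(g)\,a$$
defines a difference torsor under $(G,\sigma_G)$. Thus a morphism of varieties $a:Z\to G$ is a family of such torsors. Its Frobenius reduction is
$$Z_q:=\{(z,g)\in Z\times G\ |\ F_q(g)=\sigma_G(g)\,a(z)\}.$$
This is the pullback along $a$ of the map $L_q:G\to G$, $L_q(g)=\sigma_G(g)^{-1}F_q(g)$. For $\sigma_G=\id$, it is the Lang cover of $Z$, with group $G(\Ff_q)$.
\begin{theorem}\label{torsors}
Let $\mathcal{P}$ be a perverse sheaf on $G$, and let $a:Z\to G$ be any morphism.
\begin{enumerate}
\item We have $\dim H^j_c(G,L_q^*\mathcal{P})=O(q^{n-|j|})$ for every $j$.
\item For every $i$, the sequence $b^i_c(Z_q)/|G(\Ff_q)|$ converges. If $G$ is linear, the error is $O(1/q)$.
\item If $Z$ is smooth of pure dimension $d$ and $a$ is quasi-finite and affine, then $b^{d+j}_c(Z_q)=O(q^{n-|j|})$. In particular, the limit in item $(2)$ is zero for $i\neq d$.
\end{enumerate}
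\end{theorem}
\begin{proof}
The map $\mu(g,g'):=\sigma_G(g)^{-1}g'$ is smooth of relative dimension $n$. Hence $\mu^*\mathcal{P}[n]$ is a perverse kernel on $G$, and
$$H^j_q(\mu^*\mathcal{P}[n])=H^j_c(G,L_q^*\mathcal{P}).$$
So item (1) is a case of Theorem \ref{vanish}. Item (3) is item (1) for $\mathcal{P}=a_!\Lambda[d]$.

For item (2), we apply Corollary \ref{complexes} to $\mu^*a_!\Lambda[n]$ and to the diagonal kernel $\Lambda_\Delta[n]$. The latter counts $G(\Ff_q)$ and has degree $1$. Connected linear groups are rational over $k$, which gives the error term.
\end{proof}
For $\sigma_G=\id$, an irreducible representation $\rho$ of $G(\Ff_q)$ defines a local system $\Ll_\rho$ on $G$, and $(L_q)_*\Lambda=\bigoplus_\rho\Ll_\rho^{\oplus\dim\rho}$. The projection formula turns item (1) into the following.
\begin{cor}\label{generic2}
For every perverse sheaf $\mathcal{P}$ on $G$ and every $j$,
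$$\sum_\rho\dim\rho\cdot\dim H^j_c(G,\mathcal{P}\otimes\Ll_\rho)=O(q^{n-|j|}).$$
\end{cor}
\begin{remark}
If $G$ is commutative, Corollary \ref{generic2} shows that $H^j_c(G,\mathcal{P}\otimes\Ll_\rho)$ is non-zero for only $O(q^{n-|j|})$ characters $\rho$. This is the stratified vanishing theorem of \cite{FFK}. That work also compares cohomology with and without supports, which we do not do. For a general $G$, the corollary says that the Plancherel average of $\dim H^j_c(G,\mathcal{P}\otimes\Ll_\rho)/\dim\rho$ is $O(q^{-|j|})$.
\end{remark}

\end{document}
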